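\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mcl}{\mathcal}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\TAP}{TAP}

\begin{document}

\title[The $5/2$ law for overlap interfaces]{The Franz--Parisi--Virasoro $5/2$ law\\ for overlap interfaces in spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

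\begin{abstract}
We study a lattice spin glass with $N$ Ising spins per site, in the Kac limit of large $N$. Franz, Parisi and Virasoro predicted in 1994 that forcing the overlap of two replicas to take different values on opposite faces of a box of side $L$ costs a free energy of order $L^{d-5/2}$. On this basis they proposed $5/2$ as the lower critical dimension. We prove their scaling law for this model, in zero field and at every temperature below the critical one, and we identify the constant. The result includes boundary overlaps of opposite signs, which the original computation left aside. The proof makes the mechanism of simultaneous replica-symmetry breaking of \cite{CM} quantitative.
\end{abstract}

\maketitle

\section{Introduction}

In a mean-field spin glass with full replica-symmetry breaking, the overlap of two replicas can be placed anywhere in an interval at no extensive cost. When the model has a spatial structure, one can ask for the price of placing it at different values in different regions. For a box of side $L$ in dimension $d$, the analogous price is of order $L^{d-1}$ in the Ising ferromagnet and $L^{d-2}$ in the Heisenberg ferromagnet. Franz, Parisi and Virasoro \cite{FPV} predicted that for spin glasses, mean-field theory gives $L^{d-5/2}$. The goal of this paper is to prove this prediction. Our starting point is the identity used by Chen and Mourrat \cite{CM} to show that interacting species break replica symmetry simultaneously. We view each lattice site as a species, and we measure the cost of pulling the species apart.

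We fix $d\ge1$, $\gamma>0$ and $\beta>1$. On the box $\Lambda=\{1,\dots,L\}^d$, we set
\[
(\Delta f)_z=\sum_{z'\in\Lambda,\,z'\sim z}(f_{z'}-f_z),\qquad K=(1-\gamma\Delta)^{-1}.
\]
The matrix $K$ is the transition kernel of a continuous-time random walk observed at an exponential time. Hence it is symmetric and stochastic, its eigenvalues lie in $(0,1]$, and $0<K_{zz'}\le e^{-c|z-z'|}$ with $c=c(d,\gamma)>0$. This lattice version of Kac's exponential potential produces exactly a square-gradient term in the free-energy functional, as in \cite{FPV}. Each site carries $N$ spins. For $\sigma\in\{-1,1\}^{\Lambda\times N}$, the energy is
\begin{equation}\label{e.H}
H_N(\sigma)=\frac{\beta}{\sqrt{2N}}\sum_{z,z'\in\Lambda}\sqrt{K_{zz'}}\sum_{i,j=1}^N g^{zz'}_{ij}\,\sigma_{z,i}\,\sigma_{z',j},
\end{equation}
where the $g^{zz'}_{ij}$ are independent standard Gaussians. In terms of the \textbf{overlap profile} $R=R(\sigma,\sigma')=(N^{-1}\sigma_z\cdot\sigma'_z)_{z\in\Lambda}$, we have $\E[H_N(\sigma)H_N(\sigma')]=\frac{N\beta^2}{2}R\cdot KR$. We write $Z_N=\sum_\sigma e^{H_N(\sigma)}$, and $\langle\cdot\rangle$ for the Gibbs average over two independent replicas $\sigma,\sigma'$. Given $p_1<p_2$, we consider the event
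\[
\mcl A=\big\{R_z\le p_1\text{ whenever }z_1=1,\ \text{ and }\ R_z\ge p_2\text{ whenever }z_1=L\big\},
\]
and we measure the cost of the interface by
\[
\mcl I^-_L=\liminf_{N\to\infty}-\frac1N\E\log\langle\one_{\mcl A}\rangle,\qquad
\mcl I^+_L=\limsup_{N\to\infty}-\frac1N\E\log\langle\one_{\mcl A}\rangle .
\]
Nothing is imposed on the profile between the two faces.

The answer involves the Sherrington--Kirkpatrick (SK) model, which is the case $L=1$. For a function $a$ on $[0,1]$, let $\Phi_a$ solve the Parisi PDE
\begin{equation}\label{e.pde}
\partial_t\Phi_a+\frac{\beta^2}{2}\big(\partial_x^2\Phi_a+a(t)(\partial_x\Phi_a)^2\big)=0,\qquad \Phi_a(1,x)=\log2\cosh x,
\end{equation}
and let
\[
\mcl P(a)=\Phi_a(0,0)-\frac{\beta^2}{2}\int_0^1ta(t)\,\d t .
\]
The limit free energy of the SK model is the minimum of $\mcl P$ over distribution functions \cite{Gue,Tal}, and the minimizer $\alpha$ is unique \cite{ACu}. We rely on the following theorem of Lopatto \cite[Theorem~1.1]{Lop}; the case of $\beta$ close to $1$ was treated earlier by Zhou \cite{Zho}. For every $\beta>1$, there are $q\in(0,1)$ and $\rho\in C^\infty([0,q])$ such that
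\begin{equation}\label{e.frsb}
\supp\d\alpha=[0,q]\qquad\text{and}\qquad\alpha(t)=\int_0^t\rho\quad\text{for }t\in[0,q).
\end{equation}
We write $\Phi=\Phi_\alpha$. For a Brownian motion $B$, we let $\d X_t=\beta^2\alpha(t)\partial_x\Phi(t,X_t)\,\d t+\beta\,\d B_t$ with $X_0=0$, and we set $\mu(t)=\E[\partial_x^2\Phi(t,X_t)^3]>0$. We extend $\rho$ and $\mu$ as even functions, and define on $[-q,q]$
\[
\kappa=\beta\,\gamma^{5/4}\,\rho^{3/4}\,(2\mu)^{-1/4}.
\]
Finally, we introduce the universal constant
\begin{equation}\label{e.cstar}
c_\star=\inf\Big\{\int_0^\infty\Big(\big(1-\sqrt W\big)^2+\tfrac14(W'')^2\Big)\ :\ W\in H^2_{\rm loc}([0,\infty)),\ W\ge0,\ W(0)=W'(0)=0\Big\}.
\end{equation}

\begin{theorem}[Cost of an interface]\label{t.main}
For every $d\ge1$, $\gamma>0$, $\beta>1$ and $-q<p_1<p_2<q$, we have
\[
\lim_{L\to\infty}\frac{\mcl I_L^-}{L^{d-5/2}}=\lim_{L\to\infty}\frac{\mcl I_L^+}{L^{d-5/2}}=c_\star\Big(\int_{p_1}^{p_2}\kappa(u)^{2/5}\,\d u\Big)^{5/2}\in(0,\infty).
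\]
\end{theorem}

In particular, the cost tends to zero for $d\le2$ and to infinity for $d\ge3$. By H\"older's inequality, the limit is the infimum of $c_\star\int_0^1\kappa(U)|U'|^{5/2}$ over profiles $U$ joining $p_1$ to $p_2$. We stress that $N$ is sent to infinity before $L$. This is the saddle-point regime in which the computation of \cite{FPV} takes place. We make no claim about phase transitions at fixed $N$.

The computation of \cite{FPV} uses the replica method, a Landau expansion near the critical temperature, and a variational ansatz that its authors expected to give a lower bound. It concerns positive $p_1$ and $p_2$. The case of opposite signs is singled out there as the one that bears on the Edwards--Anderson order parameter. The computation was extended to more general effective Hamiltonians in \cite{AFP}, and the value $5/2$ is supported by simulations \cite{Boe,CGGPV,MP}; see also \cite{FPR} for recent work in physics on the locking of overlaps. The closest rigorous work is that of Franz and Toninelli. They identified the free energy in the Kac limit \cite{FT1}. In \cite{FT2} they bounded the probability of an overlap profile by interpolation, and studied the resulting functional near the critical point, assuming a gradient expansion. To our knowledge, neither a lower nor an upper bound of order $L^{d-5/2}$ had been proved.

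Let us explain where the exponent comes from. As one descends the tree of states, the overlap at site $z$ increases along a ``clock'' $\tau_z$, and the variance of the cavity field at $z$ is $\beta^2(K\tau)_z$. The identity of \cite[Lemmas~5.3 and~5.7]{CM} then reads
\begin{equation}\label{e.key}
\d\tau_z=\beta^2\,\E[A_z^2]\,(K\,\d\tau)_z,
\end{equation}
where $A_z>0$ is the Hessian of the solution to the Parisi PDE along its characteristic. Thus no clock can stop while another one runs, which is simultaneous replica-symmetry breaking. Now, two replicas with profile $u$ must separate at a moment when $\tau_z=|u_z|$ for every $z$. Each clock must therefore slow down near $|u_z|$ and wait for the others, without ever stopping. Suppose that this takes place in a layer of width $\delta$. The lag between neighboring clocks costs $\delta|\nabla u|^2$ per site. The ratio $\d\tau_z/(K\d\tau)_z$ differs from $1$ by about $|\nabla u|^2/\delta^2$, so \eqref{e.key} forces $A_z$ away from its optimal value, and this costs $|\nabla u|^4/\delta^3$. The two terms balance at $\delta=|\nabla u|^{1/2}$, giving $|\nabla u|^{5/2}$.

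We turn this picture into the upper bound by constructing the two replicas. The construction draws on the incremental algorithms of \cite{Sub1,Mon,AMS}, their branching versions \cite{AM,Sel}, and the species-dependent clocks of \cite{HS}. The lower bound uses the two-replica interpolation of \cite{Tal}, with a trial path that is an optimized form of the ansatz of \cite{FPV}. The two bounds match because they lead to a pair of dual convex problems.

\medskip

\noindent\textbf{Organization of the paper.} Section~\ref{s.pde} contains two second-order estimates around the Parisi solution of the SK model. In Section~\ref{s.layer}, we study the problem \eqref{e.cstar} and its dual. Section~\ref{s.interp} bounds the free energy of two constrained replicas from above, and Section~\ref{s.constr} bounds it from below. We prove Theorem~\ref{t.main} in Section~\ref{s.proof}.

\section{The Parisi PDE and its martingale}\label{s.pde}

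In this section, we compute the effect of a localized perturbation, first of the order parameter and then of the clock.

\subsection{Basic properties}
If $a:[0,1]\to[0,2]$ is a step function, monotone or not, then \eqref{e.pde} is solved by the Cole--Hopf transformation. The solution is even in $x$, the difference $\Phi_a-\log2\cosh$ is bounded, $|\partial_x\Phi_a|<1$, and $\partial_x^2\Phi_a$ is positive and bounded. The maximum principle gives $|\Phi_a-\Phi_{a'}|\le\frac{\beta^2}{2}\|a-a'\|_{L^1}$. This defines $\Phi_a$ and $\mcl P(a)$ for every measurable $a:[0,1]\to[0,2]$. For $m\in[-1,1]$, we set
\[
\Phi_a^*(t,m)=\inf_{x\in\R}\big(\Phi_a(t,x)-mx\big),\qquad S(m)=\inf_{x\in\R}(\log2\cosh x-mx).
\]

The spatial derivatives of $\Phi$ of positive order are bounded and continuous, and \eqref{e.pde} holds classically for $t\ne q$ \cite[Proposition~4.7]{CM}. The cascade representation \cite[Lemma~4.5]{CM} shows that, up to a function of $t$, $\Phi(t,\cdot)$ is an average of translates of $\log\cosh$. Hence
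\begin{equation}\label{e.der}
0<\partial_x^2\Phi\le1-(\partial_x\Phi)^2,\qquad|\partial_x^3\Phi|\le2\,\partial_x^2\Phi .
\end{equation}
We define $A$ by $A(t,\partial_x\Phi(t,x))=\partial_x^2\Phi(t,x)$, and $A(t,m)=0$ for $|m|\ge1$. By \eqref{e.der}, $A(t,\cdot)$ is $2$-Lipschitz and at most $1$. By It\^o's formula, $\mu$ is Lipschitz, and $M^\star_t=\partial_x\Phi(t,X_t)$ satisfies $\d M_t^\star=\beta A(t,M^\star_t)\,\d B_t$. Setting $\Gamma(t)=\E[(M_t^\star)^2]$, we get the one-site form of \eqref{e.key},
\[
\Gamma'(t)=\beta^2\,\E[A(t,M_t^\star)^2],
\]
which is continuous and positive on $[0,1]$. The optimality of $\alpha$ implies that $r\mapsto\int_r^1(\Gamma(t)-t)\,\d t$ is minimal at every point of $\supp\d\alpha$; see \cite{ACp,JT}. By \eqref{e.frsb}, this means that
\begin{equation}\label{e.opt}
\Gamma(t)=t\quad\text{for }t\in[0,q],\qquad\int_q^r(\Gamma(t)-t)\,\d t\le0\quad\text{for }r\in[q,1].
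\end{equation}

Let $\mcl M$ be the set of $(-1,1)$-valued martingales $M_t=\int_0^tY\,\d B$, $t\in[0,1]$, where $Y$ is bounded and progressively measurable for the filtration of $B$. For $M\in\mcl M$, we set
\begin{gather*}
\mcl V_a(M)=\E S(M_1)+\int_0^1\Big(\beta\,\E Y_t+\frac{\beta^2}{2}a(t)\big(\E M_t^2-t\big)\Big)\d t,\\
\mcl L(M)=\int_0^1\E\frac{(Y_t-\beta A(t,M_t))^2}{2A(t,M_t)}\,\d t .
\end{gather*}
The next lemma is a version of the representations in \cite{ACu,AMS,Mou}.

\begin{lemma}[Martingale representation]\label{l.rep}
Let $a:[0,1]\to[0,2]$ be measurable.
\begin{enumerate}
\item We have $\mcl P(a)=\sup_{M\in\mcl M}\mcl V_a(M)$.
\item For every $M\in\mcl M$, we have $\E\Phi_a^*(q,M_q)\ge\E S(M_1)+\int_q^1(\beta\,\E Y_t+\frac{\beta^2}{2}a(t)\E M_t^2)\,\d t$.
\item For every $M\in\mcl M$, we have $\mcl V_\alpha(M)=\mcl P(\alpha)-\mcl L(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
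Suppose that $a$ is a step function or $a=\alpha$, and define $A_a$ from $\Phi_a$ as above. The function $\Phi_a^*$ is bounded. For $|m|<1$ and all but finitely many $t$, it satisfies $\partial_m^2\Phi_a^*=-1/A_a$ and $\partial_t\Phi^*_a=-\frac{\beta^2}{2}(A_a+am^2)$. We apply It\^o's formula until $|M|$ reaches $1-1/n$, and let $n\to\infty$ by bounded and monotone convergence. This gives, for $r\in[0,1]$,
\[
\E\Phi_a^*(r,M_r)=\E S(M_1)+\int_r^1\E\Big[\beta Y_t+\frac{\beta^2}{2}a(t)M_t^2+\frac{(Y_t-\beta A_a(t,M_t))^2}{2A_a(t,M_t)}\Big]\d t .
\]
The last term is nonnegative, and it vanishes for the analogue of $M^\star$ built from $a$. Since $\Phi_a^*(0,0)=\Phi_a(0,0)$, the three claims follow. The first two extend to general $a$ by approximation in $L^1$.
\end{proof}

\subsection{Localized perturbations}
In the next two statements, $C_0$ is a given constant, $C$ depends only on $\beta$ and $C_0$, and $\delta>0$ is small enough in terms of these.

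\begin{proposition}[Perturbation of the order parameter]\label{p.order}
Let $u\in[0,1]$, and let $f$ be a Lipschitz function supported in $[u-C_0\delta,u+C_0\delta]\cap(0,q)$, with $|f|\le C_0\delta^2$. If $a=\alpha-f'+\delta^{11/4}\alpha\one_{[0,u)}$ takes values in $[0,2]$, then
\[
\mcl P(a)\le\mcl P(\alpha)+\frac{\beta^6}{2}\mu(u)\int f^2+C\delta^{21/4}.
\]
\end{proposition}

\begin{proof}
Fix $M\in\mcl M$, and write $\ell=\mcl L(M)$, $A_t=A(t,M_t)$ and $D_t=Y_t-\beta A_t$. Since $A\le1$, we have $\int\E D_t^2\,\d t\le2\ell$. Gronwall's lemma then gives
\begin{equation}\label{e.strong}
\sup_t\E|M_t-M_t^\star|^2\le C\ell .
\end{equation}
By Lemma~\ref{l.rep}(3) and an integration by parts,
\[
\mcl V_a(M)-\mcl P(\alpha)=-\ell+\frac{\beta^2}{2}\int f(t)(\E Y_t^2-1)\,\d t+\frac{\beta^2}{2}\delta^{11/4}\int_0^u\alpha(t)(\E M_t^2-t)\,\d t .
\]
By \eqref{e.opt} and \eqref{e.strong}, the last integral is at most $C\sqrt\ell$, and for $t<q$,
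\[
\E Y_t^2-1=2\beta\,\E[A_tD_t]+\E D_t^2+O(\sqrt\ell).
\]
Using $\int|f|\le C\delta^3$ and the Cauchy--Schwarz inequality, we obtain
\[
\mcl V_a(M)-\mcl P(\alpha)\le-\ell+\beta^3\Big(2\ell\int f(t)^2\,\E A_t^3\,\d t\Big)^{1/2}+C\delta^2\ell+C\delta^{11/4}\sqrt\ell .
\]
Since $\int f^2\le C\delta^5$, the right-hand side is negative unless $\ell\le C\delta^5$. In that case the last two terms are $O(\delta^{21/4})$, and $\E A_t^3=\mu(u)+O(\delta)$ on the support of $f$, by \eqref{e.strong}. The first two terms add up to at most $\frac{\beta^6}{2}\int f(t)^2\,\E A_t^3\,\d t$. We conclude by Lemma~\ref{l.rep}(1).
\end{proof}

\begin{proposition}[Perturbation of the clock]\label{p.clock}
Let $u\in[0,q]$, and let $b$ be a measurable function vanishing outside $[u-C_0\delta,u+C_0\delta]\cap[0,q]$, with
\[
|b|\le C_0\delta,\qquad\int|b|\le C_0\delta^3,\qquad\int b^2\le C_0\delta^5 .
\]
There is $M\in\mcl M$ such that $\E M_t^2=\Gamma(t)+\int_0^tb$ for every $t\in[0,1]$, and
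\[
\mcl L(M)\le\frac{1}{8\beta^2\mu(u)}\int b^2+C\delta^6 .
\]
\end{proposition}

\begin{proof}
Set $\tilde b=b/(2\beta^2\mu(u))$ and $\tilde A=A+\tilde bA^2$. We solve $\d M_t=\beta c_t\tilde A(t,M_t)\,\d B_t$ with $M_0=0$, where $c_t$ is the projection onto $[1/2,2]$ of
\[
\Big(\frac{\Gamma'(t)+b(t)}{\beta^2\,\E[\tilde A(t,M_t)^2]}\Big)^{1/2}.
\]
The numerator is bounded above and below, so $c_t$ is a Lipschitz function of $M_t\in L^2$, and Picard iteration gives a solution. Since $|\tilde A|\le C(1-m^2)$ on $[-1,1]$, the process $\operatorname{artanh}M$ has bounded coefficients. Hence $M\in\mcl M$.

We compare the laws of $M$ and $M^\star$. Fix $t$ and $j\in\{2,3\}$. For $s\le t$, let $G(s,x)$ be the expectation of $\partial_x^2\Phi(t,X_t)^j$ for the diffusion $X$ started from $x$ at time $s$. The drift of $X$ has bounded spatial derivatives, so $\partial_xG$ and $\partial_x^2G$ are bounded, uniformly in $t$. Define $\tilde G$ by $\tilde G(s,\partial_x\Phi(s,x))=G(s,x)$. Then $\partial_s\tilde G+\frac{\beta^2}{2}A^2\partial_m^2\tilde G=0$, and by \eqref{e.der} the functions
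\[
A\,\partial_m\tilde G=\partial_xG,\qquad A^2\partial_m^2\tilde G=\partial_x^2G-\partial_xG\,\frac{\partial_x^3\Phi}{\partial_x^2\Phi}
\]
are bounded. It\^o's formula for $\tilde G(s,M_s)$ therefore gives
\[
\big|\E A(t,M_t)^j-\E A(t,M^\star_t)^j\big|\le C\eps_t,\qquad\text{where }\eps_t=\int_0^t\big(|c_s-1|+|b(s)|\big)\d s .
\]
It follows that $\beta^2\E[\tilde A(t,M_t)^2]=\Gamma'(t)+b(t)+O(\eps_t+\delta|b(t)|)$, and so $|c_t-1|\le C(\eps_t+\delta|b(t)|)$. By Gronwall's lemma, $\eps_t\le C\delta^3$. In particular the projection is inactive, and $\E Y_t^2=\Gamma'(t)+b(t)$. Finally, writing $A_t=A(t,M_t)$, we have
\[
Y_t-\beta A_t=\beta A_t\big(\tilde b(t)A_t+O(\delta^3+\delta|b(t)|)\big).
\]
Hence $\mcl L(M)=\frac{\beta^2}{2}\mu(u)\int\tilde b^2+O(\delta^6)$, as claimed.
\end{proof}

\section{The transition layer}\label{s.layer}

In this section, we produce the test functions for both bounds. We write
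\begin{gather*}
\mcl E_1(W)=\int_0^\infty\big(1-\sqrt W\big)^2,\qquad\mcl E_2(W)=\frac14\int_0^\infty(W'')^2,\\
\mcl D_1(e)=-e'(0)-\int_0^\infty\frac{(e'')^2}{1+e''},\qquad\mcl D_2(e)=\int_0^\infty e^2 .
\end{gather*}

\begin{proposition}[Duality]\label{p.layer}
We have $0<c_\star<\infty$, and the following holds for every $\eta>0$.
\begin{enumerate}
\item There is a smooth $W$, positive on $(0,\infty)$, with $W(t)=t^2$ for small $t$ and $W(t)=1$ for large $t$, such that $\mcl E_1(W)+\mcl E_2(W)\le c_\star+\eta$.
\item There is $e\in C_c^\infty([0,\infty))$ with $e''>-1$ such that $\mcl D_1(e)-\mcl D_2(e)\ge c_\star-\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly $c_\star<\infty$. A minimizing sequence is bounded in $H^2(0,T)$ for every $T$, so there is a minimizer $W$ by lower semicontinuity. Since $W(0)=0$, we have $c_\star\ge\mcl E_1(W)>0$.

\textit{Step~1.} We show that $W>0$ on $(0,\infty)$. For nonnegative $\varphi\in C_c^\infty(0,\infty)$, comparing $W$ with $W+\eps\varphi$ and using monotone convergence gives
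\[
\int W^{-1/2}\varphi\le\int\varphi+\frac12\int W''\varphi'' .
\]
Hence $W^{-1/2}$ is locally integrable on $(0,\infty)$. Also, $W''(t)+t^2$ is convex there, and so locally bounded. At a zero $t_0>0$ we would have $W(t)\le C(t-t_0)^2$, contradicting integrability. The Euler--Lagrange equation therefore holds, $W$ is smooth on $(0,\infty)$, and $e=W''/2$ satisfies
\begin{equation}\label{e.EL}
e''=W^{-1/2}-1 .
\end{equation}

\textit{Step~2.} We examine the endpoints. Both integrands in \eqref{e.cstar} have vanishing integral over $[n,n+1]$ as $n\to\infty$, which implies $W\to1$ and $W'\to0$. Thus $W-1\in H^2(0,\infty)$. By \eqref{e.EL}, $e\in H^2(1,\infty)$, and $e,e',e''$ tend to zero at infinity.

Near $0$, the function $e$ is convex by \eqref{e.EL}, so it has a limit in $(-\infty,+\infty]$. If the limit were infinite, then $W\ge t^2$ and $0\le e''\le1/t$ near $0$, which would make $e$ bounded. So $e$ is bounded. Hence $W=O(t^2)$, $W'=O(t)$ and, by convexity, $e'=O(1/t)$.

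\textit{Step~3.} For Part~(1), we cut off $W-1$ far from the origin, and we interpolate between $t^2$ and $W$ with a cutoff at a small scale $t_0$. The second derivative stays bounded on $[0,t_0]$, so the latter change costs $O(t_0)$.

For Part~(2), note that by \eqref{e.EL},
\[
e''-\frac{(e'')^2}{1+e''}=1-\sqrt W=\big(1-\sqrt W\big)^2+e''W .
\]
We integrate over $[t_0,\infty)$, integrate by parts twice, and use $eW''=2e^2$, to get
\[
(\mcl D_1-\mcl D_2)\big(e(t_0+\cdot)\big)=\int_{t_0}^\infty\Big(\big(1-\sqrt W\big)^2+e^2\Big)-(e'W-eW')(t_0).
\]
By Step~2, this tends to $c_\star$ as $t_0\to0$. Cutting off $e(t_0+\cdot)$ far from the origin is a small change in both $H^2$ and $C^2$, which completes the proof.
\end{proof}

\section{Interpolation along matrix-valued paths}\label{s.interp}

We view a pair of replicas as a vector spin glass. For $u\in[-1,1]^\Lambda$ and $\eta\ge0$, we write
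\[
Z_N(u,\eta)=\sum_{\sigma,\sigma':\ |R(\sigma,\sigma')-u|_\infty\le\eta}e^{H_N(\sigma)+H_N(\sigma')} .
\]

\subsection{The interpolation bound}
A family $(a_u)_{u\in[-1,1]}$ of functions from $[0,1]$ to $[0,2]$ is \textbf{admissible} if each
\[
\hat a_u=\tfrac12a_u\one_{[0,|u|)}+a_u\one_{[|u|,1]}
\]
is a distribution function. Denoting by $\hat a_u^{-1}$ its quantile function, we define an increasing matrix-valued path $\pi_u$, decomposed as in \cite[Section~3]{CM}, by
\[
\pi_u=Q_u\circ\hat a_u^{-1},\qquad Q_u(t)=\begin{pmatrix}t&\sgn(u)\min(t,|u|)\\ \sgn(u)\min(t,|u|)&t\end{pmatrix}.
\]
With $|\cdot|$ the Frobenius norm, we set
\[
\Xi(u,u')=(u-u')^2-\frac12\int_0^1|\pi_u(s)-\pi_{u'}(s)|^2\,\d s .
\]
Sums over $z\sim z'$ below run over unoriented edges.

\begin{proposition}[Bound for two replicas]\label{p.interp}
Let $(a_u)$ be admissible, let $u\in[-1,1]^\Lambda$ be a possible value of $R(\sigma,\sigma')$, and let $\bar u=Ku$. Then
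\[
\frac1N\E\log Z_N(u,0)\le2\sum_z\mcl P(a_{\bar u_z})-\frac{\beta^2\gamma}{2}\sum_{z\sim z'}\Xi(\bar u_z,\bar u_{z'}).
\]
\end{proposition}

\begin{proof}
Write $Q=(Q_{u_z}(1))_z$, $\bar Q=KQ=(Q_{\bar u_z}(1))_z$ and $\pi=(\pi_{\bar u_z})_z$. A dot denotes the scalar product over sites and matrix entries. Let $\mathfrak R$ be the continuous cascade of \cite[Section~2]{CM}. Given $\mathfrak R$, let $\mathsf w_{z,i}(\mathbf h)$ be independent $\R^2$-valued Gaussian fields with covariance $\pi_{\bar u_z}(\mathbf h\wedge\mathbf h')$. With $\varsigma_{z,i}=(\sigma_{z,i},\sigma'_{z,i})$, we set
\[
\varphi(r)=\frac1N\E\log\int\sum_{R(\sigma,\sigma')=u}\exp\Big(\sqrt r\big(H_N(\sigma)+H_N(\sigma')\big)+\beta\sqrt{1-r}\sum_{z,i}\mathsf w_{z,i}(\mathbf h)\cdot\varsigma_{z,i}\Big)\d\mathfrak R(\mathbf h).
\]
Let $\mathbf R$ be the profile of $2\times2$ overlap matrices between two samples from the associated Gibbs measure $\langle\cdot\rangle_r$. Gaussian integration by parts gives
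\[
\varphi'(r)=\frac{\beta^2}{4}\big(Q\cdot KQ-2\pi(1)\cdot Q\big)+\frac{\beta^2}{4}\E\big\langle2\pi(\mathbf h\wedge\mathbf h')\cdot\mathbf R-\mathbf R\cdot K\mathbf R\big\rangle_r .
\]
Since $K$ is positive definite, $2\pi\cdot\mathbf R-\mathbf R\cdot K\mathbf R\le\pi\cdot K^{-1}\pi$. Moreover, $\mathbf h\wedge\mathbf h'$ is uniform on $[0,1]$ under $\E\langle\cdot\rangle_r$, by \cite[Lemma~2.1]{CM}.

To bound $\varphi(0)$, we add to the exponent the quantity $\frac{\beta^2}{2}\sum_{z,i}(\bar Q-\pi(1))_z\cdot(\varsigma_{z,i}\varsigma_{z,i}^\intercal-Q_z)$, which vanishes under the constraint, and we then drop the constraint. Cascade averages are additive over independent factors; see \cite[Theorem~2.9]{Pan} for step paths, and \cite[Corollary~2.3]{CM} for the passage to the limit. Together with \cite[Lemma~4.5]{CM}, this gives
\[
\varphi(0)\le\sum_z\Psi_{\bar u_z}(0,0)-\frac{\beta^2}{2}(\bar Q-\pi(1))\cdot Q .
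\]
Here $\Psi_v$ solves $\partial_t\Psi_v+\frac{\beta^2}{2}Q_v'\cdot(\nabla^2\Psi_v+\hat a_v\nabla\Psi_v\nabla\Psi_v^\intercal)=0$ on $[0,1]\times\R^2$, with terminal value $\log2\cosh x_1+\log2\cosh x_2$. For $t\ge|v|$, we have $\Psi_v(t,x)=\Phi_{a_v}(t,x_1)+\Phi_{a_v}(t,x_2)$. For $t\le|v|$, the function $\frac12\Psi_v(t,x,\sgn(v)x)$ solves \eqref{e.pde} with $a=a_v$. These two facts are immediate for step functions and pass to the limit. Hence $\Psi_v(0,0)=2\Phi_{a_v}(0,0)$, and
\[
\varphi(1)\le2\sum_z\Phi_{a_{\bar u_z}}(0,0)+\frac{\beta^2}{4}\Big(\int_0^1\pi\cdot K^{-1}\pi-\bar Q\cdot K^{-1}\bar Q\Big).
\]
We conclude by inserting $K^{-1}=1-\gamma\Delta$ and using
\[
|Q_v(1)|^2-\int_0^1|\pi_v|^2=\int_0^1\hat a_v\,\d|Q_v|^2=4\int_0^1ta_v(t)\,\d t.\qedhere
\]
\end{proof}

\subsection{A family of trial paths}\label{ss.trial}
Fix $e$ as in Proposition~\ref{p.layer}(2), and a nonnegative $\theta\in C_c^\infty(\mcl O)$, where
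\[
\mcl O=\{u\in(p_1,p_2)\setminus\{0\}:\rho(u)>0\}.
\]
For $\delta\ge0$, we set $\delta_u=\delta\theta(u)$, $\eps=\delta^{11/4}$, and
\begin{equation}\label{e.trial}
a_u=\alpha-f_u'+\eps\alpha\one_{[0,|u|)},\qquad f_u(t)=-\rho(u)\,\delta_u^2\,e\Big(\frac{|t-|u||}{\delta_u}\Big).
\end{equation}
Here $f_u'$ is the right derivative, and $f_u=0$ if $\delta_u=0$. The term $f_u'$ rounds the corners of the path, as in \cite{FPV}. The term in $\eps$ serves only to exclude jumps of the profile near the two faces.

\begin{lemma}[Gain along an edge]\label{l.gain}
There is $C$ such that for all small $\delta\ge0$, the family \eqref{e.trial} is admissible and, for $-1\le u<u'\le1$,
\[
\Xi(u,u')\ge(u'-u)\int_u^{u'}\Big(2\delta\big(\mcl D_1(e)-C\delta\big)\rho(r)\theta(r)+\eps\alpha(|r|)\Big)\d r .
\]
\end{lemma}

\begin{proof}
We study $\pi_u$ for $u\ge0$; the case $u\le0$ is identical. For $u\in\supp\theta$, $t\neq u$ and $|t-u|\le C\delta$, we have
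\begin{equation}\label{e.partials}
\partial_ta_u=\rho(u)(1+e'')+O(\delta)\ge c>0,\qquad\partial_ua_u=-\rho(u)e''+O(\delta),
\end{equation}
where $e''$ is evaluated at $|t-u|/\delta_u$. At points $t\ne u$ outside $\supp f_u$, the function $a_u$ is locally nondecreasing in $t$ and independent of $u$. At $t=u$, the function $\hat a_u$ has a nonnegative jump, because $\alpha$ is bounded below on the positive part of $\supp\theta$. Hence the family is admissible.

The same facts show that for a large $C$, $\hat a_{u\pm r}(t+Cr)$ is nondecreasing in $r$. Thus the quantile $t_u(s)=\hat a_u^{-1}(s)$ is Lipschitz in $u$, uniformly in $s$, and so is $\pi_u(s)$.

Fix $u\in(0,1)\setminus\{q\}$. Up to finitely many values of $s$, there are three cases.
\begin{itemize}
\item If $s<a_u(u-)/2$, then $t_u<u$ and $|\partial_u\pi_u|^2=4(\partial_ut_u)^2$.
\item If $a_u(u-)/2<s<a_u(u+)$, then $t_u=u$ locally and $|\partial_u\pi_u|^2=4$.
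\item If $s>a_u(u+)$, then $t_u>u$ and $|\partial_u\pi_u|^2=2+2(\partial_ut_u)^2$.
\end{itemize}
In the first and third cases, $\partial_ut_u=-\partial_ua_u/\partial_ta_u$ if $t_u\in\supp f_u$, and $\partial_ut_u=0$ otherwise. Changing variables to $s=\hat a_u(t)$ and using \eqref{e.partials}, we find
\begin{align*}
\frac12\int_0^1|\partial_u\pi_u|^2\,\d s&=1+a_u(u+)-a_u(u-)+\int_{\supp f_u}\frac{(\partial_ua_u)^2}{\partial_ta_u}\,\d t\\
&=1-\eps\alpha(u)-2\rho(u)\delta_u\big(\mcl D_1(e)+O(\delta)\big).
\end{align*}
The result follows from the bound $|\pi_{u'}-\pi_u|^2\le(u'-u)\int_u^{u'}|\partial_r\pi_r|^2\,\d r$.
\end{proof}

There are at most $(N+1)^{|\Lambda|}$ profiles. By Gaussian concentration, for any nonempty set of possible profiles,
\begin{equation}\label{e.union}
\E\log\sum_uZ_N(u,0)\le\max_u\E\log Z_N(u,0)+o(N).
\end{equation}
In particular, we recover the analogue of the result of \cite{FT1}.

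\begin{corollary}\label{c.free}
We have $\lim_{N\to\infty}N^{-1}\E\log Z_N=|\Lambda|\,\mcl P(\alpha)$.
\end{corollary}

\begin{proof}
For the upper bound, we apply \eqref{e.union} to $Z_N^2$, and use Proposition~\ref{p.interp} and Lemma~\ref{l.gain} with $\delta=0$. For the lower bound, we note that $R\cdot KR\le|R|^2$, with equality when $\sigma=\sigma'$. Gaussian interpolation \cite{GT} then shows that the free energy is at least that of $|\Lambda|$ independent SK models.
\end{proof}

\section{Construction of two replicas}\label{s.constr}

In this section, we show that clocks compatible with \eqref{e.key} can be realized by spin configurations. The box $\Lambda$ is fixed, and constants may depend on it.

We first recall a result on the SK model, which implements an idea of \cite{Sub2}. For $m\in[-1,1]^N$, let $B_n(m)$ be the set of $(\sigma^1,\dots,\sigma^n)\in(\{-1,1\}^N)^n$ such that all overlaps $R(\sigma^i,m)$ and $R(\sigma^i,\sigma^j)$, $i\neq j$, are within $1/n$ of $R(m,m)$. For a probability measure $\nu$ on $[-1,1]$ with second moment $r$, let
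\[
\TAP(\nu)=\inf_a\Big\{\int\Phi_a^*(r,m)\,\d\nu(m)-\frac{\beta^2}{2}\int_r^1ta(t)\,\d t\Big\},
\]
where $a$ ranges over distribution functions. This is weakly continuous in $\nu$, since the functions $\Phi^*_a$ are equicontinuous. Let $\nu_m$ be the empirical measure of $m$. For the SK model and every $n$, we have, uniformly in $m$ as $N\to\infty$,
\begin{equation}\label{e.cps}
\frac1{nN}\E\log\sum_{B_n(m)}\exp\sum_{i=1}^n\big(H_N(\sigma^i)-H_N(m)\big)\ge\TAP(\nu_m)-o(1).
\end{equation}
Indeed, \cite[Theorem~1]{CPS} gives this up to any prescribed error, when the number of replicas is large and the tolerance is small. The left-hand side can only decrease if we reduce the tolerance or replace the number of replicas by a multiple of it.

\begin{proposition}[Realization of clocks]\label{p.constr}
For each $z\in\Lambda$, let $M^z=\int Y^z\,\d B\in\mcl M$ satisfy $\E(M_t^z)^2=\Gamma(t)$ for $t\in[q,1]$, and let $v_z:[0,2]\to[0,q]$ be an increasing homeomorphism. Assume that $\tau_z(s)=\E(M^z_{v_z(s)})^2$ is strictly increasing in $s$, and that
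\begin{equation}\label{e.compat}
v(s)=K\tau(s)\qquad\text{for every }s\in[0,2].
\end{equation}
Let $\iota\in\{-1,1\}^\Lambda$ and $u_z=\iota_z\tau_z(1)$. Then, with $a_\circ=\one_{[q,1]}$, we have for every $\eta>0$
\[
\liminf_{N\to\infty}\frac1N\E\log Z_N(u,\eta)\ge2\sum_z\mcl V_{a_\circ}(M^z)-\mcl W,\qquad\text{where }\ \mcl W=2\beta\sum_{z,z':\,\iota_z\ne\iota_{z'}}\sqrt{K_{zz'}|u_z|}.
\]
\end{proposition}

\begin{proof}
We build two points $m,m'$ of the cube, which share their increments up to the sign $\iota$ for $s\le1$ and have orthogonal increments afterwards. We then sum over spins around these points.

\textit{Step~1.} We discretize time. Parametrizing $[0,1]$ and $[1,2]$ proportionally to $\sum_zv_z$, we may assume that $v$ is Lipschitz. Let $k$ be a power of $2$. For $1\le j\le2k$, let $v_z^j$ and $\tau_z^j$ be the increments of $v_z$ and $\tau_z$ over $[\frac{j-1}{k},\frac jk]$, and let $\sqrt{v^j_z}\,G^j_z$ be the corresponding increment of $B\circ v_z$. Continuity of translations in $L^1$ gives
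\begin{equation}\label{e.transl}
\sum_{j<2k}|v_z^{j+1}-v_z^j|\to0\qquad(k\to\infty).
\end{equation}
There are bounded measurable functions $y_z^j=y_z^j(G_z^1,\dots,G_z^{j-1})$ such that $v_z^j\,\E(y_z^j)^2=\tau_z^j$, and such that the step process with values $y_z^j$ converges to $Y^z$ in $L^2([0,q]\times\Omega)$ as $k\to\infty$. To see this, we project $Y^z$ onto such step processes. We then rescale each step, or replace it by a constant if it vanishes, so that it has the same $L^2$ norm as $Y^z$ on its interval. This at most doubles the error.

\textit{Step~2.} We define an iteration, using the conditioning method of \cite{Bol}. Write $H_N(\sigma)=\frac\beta2\sigma\cdot J\sigma$ with $J$ symmetric. The moments of $\|J\|$ are bounded in $N$, and
\begin{equation}\label{e.covJ}
\E[(x\cdot Jy)(x'\cdot Jy')]=N\,R(x,x')\cdot KR(y,y')+N\,R(x,y')\cdot KR(y,x').
\end{equation}
Let $\hat g^1,\hat g^2,\dots$ be standard Gaussian vectors in $\R^{\Lambda\times N}$, independent of each other and of $J$, and let $g^1=\hat g^1$. Given $g^1,\dots,g^j$ with $j\le2k$, we define, coordinate by coordinate,
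\[
x_z^j=\sqrt{v_z^j}\;y_z^j(g_z^1,\dots,g_z^{j-1})\,g_z^j .
\]
For $2k<j\le3k$, we define $x_z^j$ by the formula for $x_z^{j-k}$, applied to the sequence
\[
(\iota_zg_z^1,\dots,\iota_zg_z^k,g_z^{2k+1},\dots,g_z^j),
\]
and we set $(v^j,\tau^j,y^j)=(v^{j-k},\tau^{j-k},y^{j-k})$. Let $P_j$ be the orthogonal projection onto the vectors whose block at each site $z$ is orthogonal to $x_z^1,\dots,x_z^j$. We set $\tilde x^j=P_{j-1}x^j$ and
\[
g_z^{j+1}=\frac{(P_jJ\tilde x^j)_z}{\sqrt{(KR(\tilde x^j,\tilde x^j))_z}}+\big((1-P_j)\hat g^{j+1}\big)_z,
\]
with $g^{j+1}=\hat g^{j+1}$ if $\tilde x^j=0$.

Let $\mcl F_j$ be generated by $g^1,\dots,g^j$ and $J(1-P_{j-1})$. We claim that, given $\mcl F_j$, the matrix $P_{j-1}JP_{j-1}$ has the law it would have if $J$ were independent of $\mcl F_j$. If this holds for $j$, then \eqref{e.covJ} shows that $P_jJP_j$ and $P_{j-1}J(P_{j-1}-P_j)$ are conditionally independent, so it holds for $j+1$. By \eqref{e.covJ} again, $g^{j+1}$ is a standard Gaussian vector independent of $\mcl F_j$.

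\textit{Step~3.} We compute overlaps and energies. Limits in $N$ hold in probability. The vectors $g^j$ are independent, so the law of large numbers gives $R(x^i,x^j)\to\tau^j\one_{i=j}$. Hence $|x^j-\tilde x^j|=o(\sqrt N)$, and \eqref{e.compat} gives $KR(\tilde x^j,\tilde x^j)\to v^j$. For $i>j$ we have $\tilde x^i=P_j\tilde x^i$, while $\tilde x^j\cdot J\tilde x^j$ is conditionally centered with variance $O(N)$. Therefore, for $i\ge j$,
\begin{equation}\label{e.energy}
\frac1Nx^i\cdot Jx^j\to\one_{i=j+1}\sum_z\sqrt{v_z^jv_z^{j+1}}\;\E y_z^{j+1}.
\end{equation}
We set
\[
m^0=\sum_{j\le k}x^j,\qquad m=m^0+\sum_{k<j\le2k}x^j,\qquad m'=\iota m^0+\sum_{2k<j\le3k}x^j .
\]
Then $R(m,m')\to u$. The vector $J\iota m^0$ is $\mcl F_{k+1}$-measurable, so its scalar product with $x^j$ is $O(\sqrt N)$ for $j>2k$. The blocks of $J$ satisfy $\|J_{zz'}\|\to2\sqrt{K_{zz'}}$, so $|H_N(\iota m^0)-H_N(m^0)|\le N(\mcl W+o(1))$. Combining these facts with \eqref{e.energy} and \eqref{e.transl}, we get, as $N\to\infty$ and then $k\to\infty$,
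\begin{equation}\label{e.Hm}
\frac1N\big(H_N(m)+H_N(m')\big)\ge2\beta\sum_z\int_0^q\E Y_t^z\,\d t-\mcl W-o(1).
\end{equation}
By Step~1, the empirical measures of $m_z$ and $m'_z$ converge in the quadratic Wasserstein distance to the law $\nu_z$ of $M_q^z$. We may therefore truncate all coordinates of $m$ and $m'$ to $[-1,1]$ without affecting any of these limits, and we do so. Then \eqref{e.Hm} also holds in expectation.

\textit{Step~4.} We sum over spins. From now on, $o(1)$ refers to $N\to\infty$, then $n\to\infty$, then $k\to\infty$. Let $\mathbf B(m)=\prod_zB_n(m_z)$, and write $\bar\sigma^i=\sigma^i-m$. On $\mathbf B(m)$, we have
\begin{equation}\label{e.gram}
R_z(\bar\sigma^i,\bar\sigma^j)=\big(1-R_z(m,m)\big)\one_{i=j}+O(1/n).
\end{equation}
These Gram matrices have bounded operator norm, so
\begin{equation}\label{e.bessel}
\sum_{i=1}^n(\bar\sigma^i\cdot x)^2\le CN|x|^2\qquad\text{for every }x\in\R^{\Lambda\times N}.
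\end{equation}
Define
\[
\mcl Z(m)=\sum_{\mathbf B(m)}\exp\sum_iH_N(\sigma^i),\qquad T(m,J)=\frac1{nN}\log\sum_{\mathbf B(m)}\exp\Big(\frac\beta2\sum_i\bar\sigma^i\cdot J\bar\sigma^i\Big).
\]
By \eqref{e.bessel} with $x=Jm$,
\begin{equation}\label{e.center}
\frac1{nN}\log\mcl Z(m)=\frac1NH_N(m)+T(m,J)+O\big(\|J\|n^{-1/2}\big).
\end{equation}
For deterministic $m$, we interpolate in $\E T(m,J)$ from the identity kernel to $K$. Since $1-K$ is positive semidefinite, the two-sample term in the derivative is nonnegative. Since $1-K$ annihilates constants, \eqref{e.gram} bounds the remaining term:
\[
-\frac{\beta^2}{4n}\sum_{i,j}R(\bar\sigma^i,\bar\sigma^j)\cdot(1-K)R(\bar\sigma^i,\bar\sigma^j)\ge-C\sum_z\big(R_z(m,m)-q\big)^2-\frac Cn .
\]
For the identity kernel the sites decouple, and \eqref{e.center} and \eqref{e.cps} apply. Hence
\begin{equation}\label{e.T}
\E T(m,J)\ge\sum_z\Big(\TAP(\nu_{m_z})-C\big(R_z(m,m)-q\big)^2\Big)-o(1).
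\end{equation}
To use this for our random $m$, let $P=P_{3k}$, let $J''$ be an independent copy of $J$, and set $J'=PJP+J''-PJ''P$. By Step~2, $J'$ has the law of $J$ and is independent of $(m,m')$. The rank of $J-J'$ is at most $6k|\Lambda|$, so \eqref{e.bessel} gives $|T(m,J)-T(m,J')|\le Ck\|J-J'\|/n$. The same applies to $m'$. Moreover, $\nu_z$ has second moment $q$, and Lemma~\ref{l.rep}(2) and \eqref{e.opt} give
\[
\TAP(\nu_z)\ge\E S(M_1^z)+\int_q^1\Big(\beta\,\E Y_t^z+\frac{\beta^2}{2}\big(\Gamma(t)-t\big)\Big)\d t .
\]
Together with \eqref{e.Hm}, \eqref{e.center} and \eqref{e.T}, this yields
\begin{equation}\label{e.ZZ}
\frac1{nN}\E\log\big(\mcl Z(m)\mcl Z(m')\big)\ge2\sum_z\mcl V_{a_\circ}(M^z)-\mcl W-o(1).
\end{equation}

\textit{Step~5.} We extract pairs. If $(\sigma^i)\in\mathbf B(m)$ and $(\sigma'^j)\in\mathbf B(m')$, then \eqref{e.bessel} gives $\sum_{i,j}|R(\sigma^i,\sigma'^j)-R(m,m')|^2\le Cn$. Hence there is a cyclic shift $l$ for which all but $n_0=\lceil4C/\eta^2\rceil$ of the pairs $(\sigma^i,\sigma'^{i+l})$ have a profile within $\eta/2$ of $R(m,m')$. For large $k$, we have $|R(m,m')-u|\le\eta/2$ with probability tending to $1$. On this event,
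\[
\mcl Z(m)\mcl Z(m')\le n2^n\,Z_N(u,\eta)^{n-n_0}Z_N^{2n_0}.
\]
All the normalized logarithms are $O(1+\|J\|)$, so the result follows from \eqref{e.ZZ}.
\end{proof}

\section{Proof of the main result}\label{s.proof}

Throughout this section, we set
\[
\delta=L^{-1/2},\qquad\lambda=\Big(\int_{p_1}^{p_2}\kappa^{2/5}\Big)^{5/2},
\]
so that $L^{d-1}\delta^3=L^d\delta^5=L^{d-5/2}$. By \eqref{e.frsb}, $\rho$ vanishes on no interval, so $\lambda>0$. Where $\rho>0$, we define $\theta_\star$ by the first of the following identities, and the second follows from the definition of $\kappa$:
\begin{equation}\label{e.thetastar}
2\beta^6\mu\rho^2\theta_\star^5=\lambda,\qquad\beta^2\gamma\rho\,\theta_\star=\lambda^{1/5}\kappa^{4/5}.
\end{equation}
Constants may depend on the test functions chosen below, but not on $L$.

\subsection{The lower bound}
We take $e$, $\theta$ and $(a_u)$ as in Subsection~\ref{ss.trial}, with $\mcl D_1(e)>0$ and $\theta\le\theta_\star$. Since $\int f_u^2=2\rho(u)^2\delta_u^5\mcl D_2(e)$, Proposition~\ref{p.order} and \eqref{e.thetastar} give
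\begin{equation}\label{e.site}
2\mcl P(a_u)\le2\mcl P(\alpha)+\lambda\mcl D_2(e)\delta^5+C\delta^{21/4}\qquad\text{for every }u\in[-1,1].
\end{equation}
By Lemma~\ref{l.gain} and the Cauchy--Schwarz inequality, for $u<u'$,
\begin{equation}\label{e.edge}
\Xi(u,u')\ge2\delta\big(\mcl D_1(e)-C\delta\big)\Big(\int_u^{u'}\sqrt{\rho\theta}\Big)^2+\delta^{11/4}(u'-u)\int_u^{u'}\alpha(|r|)\,\d r .
\end{equation}

Now let $u$ be any profile allowed by $\mcl A$, and let $\bar u=Ku$. Choose $\eta>0$ such that $\supp\theta\subset[p_1+\eta,p_2-\eta]$. We consider the $L^{d-1}$ lines of $\Lambda$ parallel to the first axis.

If $|u-\bar u|\le\eta$ at both ends of a line, then $\bar u$ crosses $\supp\theta$ along it. By the Cauchy--Schwarz inequality, the first terms in \eqref{e.edge} for the edges of this line add up to at least $2\delta L^{-1}(\mcl D_1(e)-C\delta)(\int\sqrt{\rho\theta})^2$.

Otherwise, since $u-\bar u=-\gamma\Delta\bar u$, one end of the line lies on an edge across which $\bar u$ changes by at least $\eta/(2d\gamma)$. For this edge, the second term in \eqref{e.edge} is at least $c\delta^{11/4}$, which is much larger than $\delta L^{-1}=\delta^3$. Each edge is selected in this way by at most two lines.

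For large $L$, we thus have, uniformly in $u$,
\[
\sum_{z\sim z'}\Xi(\bar u_z,\bar u_{z'})\ge2L^{d-5/2}\big(\mcl D_1(e)-C\delta\big)\Big(\int\sqrt{\rho\theta}\Big)^2 .
\]
We insert this and \eqref{e.site} into Proposition~\ref{p.interp}. By \eqref{e.union} and Corollary~\ref{c.free}, we obtain
\[
\liminf_{L\to\infty}L^{5/2-d}\,\mcl I_L^-\ge\beta^2\gamma\,\mcl D_1(e)\Big(\int\sqrt{\rho\theta}\Big)^2-\lambda\mcl D_2(e).
\]
As $\theta$ increases to $\theta_\star$ on $\mcl O$, the right-hand side tends to $\lambda(\mcl D_1(e)-\mcl D_2(e))$, by \eqref{e.thetastar}. Proposition~\ref{p.layer}(2) then gives
\begin{equation}\label{e.lower}
\liminf_{L\to\infty}L^{5/2-d}\,\mcl I_L^-\ge c_\star\lambda .
\end{equation}

\subsection{The upper bound}
We proceed in four steps.

\textit{Step~1.} We define the clocks. Fix $W$ as in Proposition~\ref{p.layer}(1). Let $\phi:\R\to(0,\infty)$ be the solution to $\phi'=\sqrt{W(\phi)}$ with $\phi(y)=y$ for all $y$ larger than some $y_0$, and let $w=\phi'$. Near $-\infty$, $\phi$ is a multiple of the exponential, so $|w^{(j)}|\le C_jw$ on $\R$. Since $w''/w=W''(\phi)/2$, we have
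\begin{equation}\label{e.w}
\int_\R w(1-w)^2=\mcl E_1(W),\qquad\int_\R\frac{(w'')^2}{w}=\mcl E_2(W).
\end{equation}

We fix a macroscopic profile $U=\xi^{15}:\R\to(-q,q)$ with $U(0)<p_1$ and $U(1)>p_2$. Here $\xi$ is smooth, nondecreasing, and constant on neighborhoods of $(-\infty,0]$ and of $[1,\infty)$. The high power makes $U$ flat where it changes sign. We also fix a function $\vartheta$ such that $\vartheta(t)/t$ is smooth and positive on $[0,q]$; it sets the width of the layer. Let $\zeta:(-\infty,0]\to(0,q]$ solve $\zeta'=\vartheta(\zeta)$ with $\zeta(0)=q$, and set
\[
r=(\xi^2+\delta)^{1/2},\qquad U_\delta=r^{15},\qquad h=\zeta^{-1}(U_\delta).
\]
For large $L$ and $1\le j\le4$, we have
\begin{equation}\label{e.hbounds}
h\le-c,\qquad|h^{(j)}|\le Cr^{-j},\qquad|\zeta^{(j)}|\le C\zeta',\qquad\zeta'(h)=\vartheta(U_\delta)\le Cr^{15}.
\end{equation}
We define
\[
V^\pm(x,s)=\zeta\big(h(x)\pm\delta\phi(y)\big),\qquad\text{where }y=\pm\frac{s-h(x)}{\delta}.
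\]
When $y\ge y_0$, we have $V^\pm=\zeta(s)$, which does not depend on $x$. As $s$ runs over $\R$, $V^-$ increases from $0$ to $U_\delta(x)$. As $s$ runs over $(-\infty,0]$, $V^+$ increases from $U_\delta(x)$ to $q$. We map these two ranges of $s$ onto $(0,1)$ and $(1,2]$, independently of $x$, and we let $v_z$ be the concatenation of $V^-$ and $V^+$ at $x=z_1/L$. Finally, we set $\tau=v-\gamma\Delta v$, so that $v=K\tau$.

\textit{Step~2.} We estimate the cost of the mismatch of speeds. Define $b_z$ on $[0,q]$ by $\d\tau_z=(1+b_z(v_z))\,\d v_z$. Since $\tau=v$ at both ends, $\int b_z=0$. Write $P=h\pm\delta\phi(y)$ and $\dot V=\partial_sV^\pm=\zeta'(P)w(y)$. As the lattice spacing is $L^{-1}=\delta^2$,
\[
b_z=-\gamma\,\frac{\dot V(x+\delta^2,s)+\dot V(x-\delta^2,s)-2\dot V(x,s)}{\dot V(x,s)} .
\]
This also holds on the two faces, since $\xi$ is constant near them. We have $\partial_xP=h'(1-w)$. By \eqref{e.hbounds}, $|\partial_x^jy|\le C\delta^{-1}r^{-j}$ and $|\partial_x^jP|\le C\delta^{1-j}r^{-j}$ for $1\le j\le3$. Consequently,
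\[
\frac{\partial_x^2\dot V}{\dot V}=\frac{(h')^2}{\delta^2}\frac{w''}{w}+O(\delta^{-1}r^{-2}),\qquad\frac{|\partial_x^3\dot V|}{\dot V}\le C\delta^{-3}r^{-3}.
\]
Since $r\ge\sqrt\delta$, over one lattice spacing $y$ and $P$ change by $O(\sqrt\delta)$, while $r$ and $\dot V$ change by bounded factors. Taylor's formula gives
\begin{equation}\label{e.b}
b_z=-\gamma\delta^2(h')^2\frac{w''(y)}{w(y)}+O(\delta^3r^{-3}),\qquad\text{and }b_z=0\text{ when }y\ge y_0+1 .
\end{equation}
On $\{y\le y_0+1\}$, we have $|P-h|\le C\delta$, so that
\begin{equation}\label{e.dv}
|v_z-U_\delta(x)|\le C\delta,\qquad\d v_z=(1+O(\delta))\,\delta\,\vartheta(U_\delta)\,w(y)\,|\d y| .
\end{equation}
It follows that $|b_z|\le C\delta$ and $\int|b_z|\le C\delta^3$. Summing over the two signs, and using \eqref{e.w}, \eqref{e.hbounds} and $h'=U_\delta'/\vartheta(U_\delta)$, we also get
\[
\int b_z^2=2\gamma^2\mcl E_2(W)\frac{(U_\delta')^4}{\vartheta(U_\delta)^3}\,\delta^5+O(\delta^6),
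\]
where the fraction is at most $Cr^{11}$. Proposition~\ref{p.clock} thus provides martingales $M^z$ for which $(M^z,v_z,\tau_z)$ satisfies the assumptions of Proposition~\ref{p.constr}, and
\begin{equation}\label{e.loss}
2\mcl L(M^z)\le\frac{\gamma^2\mcl E_2(W)\,(U'_\delta)^4}{2\beta^2\mu(U_\delta)\vartheta(U_\delta)^3}\,\delta^5+C\delta^6 .
\end{equation}

\textit{Step~3.} We estimate the other costs. Let $\iota_z=1$ if $\xi(z_1/L)\ge0$, and $\iota_z=-1$ otherwise. Since $\tau_z(1)=(1+O(\delta))U_\delta(z_1/L)$, the profile $u_z=\iota_z\tau_z(1)$ satisfies the inequalities defining $\mcl A$ strictly when $L$ is large. By Lemma~\ref{l.rep}(3),
\[
\mcl V_{a_\circ}(M^z)=\mcl P(\alpha)-\mcl L(M^z)-\frac{\beta^2}{2}\int\alpha(v_z)(\tau_z-v_z)\,\d v_z .
\]
Proposition~\ref{p.constr}, Corollary~\ref{c.free} and a summation by parts give
\begin{equation}\label{e.upper1}
\mcl I_L^+\le\mcl W+2\sum_z\mcl L(M^z)+\beta^2\gamma\sum_{z\sim z'}\int(v_{z'}-v_z)\big(\alpha(v_{z'})\,\d v_{z'}-\alpha(v_z)\,\d v_z\big).
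\end{equation}
If $\iota_z\ne\iota_{z'}$, then $|\xi(z_1/L)|\le C|z-z'|/L$, and so $\sqrt{|u_z|}\le C\delta^{15/4}|z-z'|^8$. For a given value of $z-z'$, there are at most $L^{d-1}|z-z'|$ such pairs. By the exponential decay of $K$,
\[
\mcl W\le CL^{d-1}\delta^{15/4}=o(L^{d-5/2}).
\]

In the last sum in \eqref{e.upper1}, only the edges with $z'_1=z_1+1$ contribute. We subtract from the integrand the differential of $\int_{v_z}^{v_{z'}}(t-v_z)\alpha(t)\,\d t$, a quantity that vanishes at both ends. The integral becomes
\[
\int\Big(\int_{v_z}^{v_{z'}}\big(\alpha(t)-\alpha(v_z)\big)\,\d t\Big)\d v_z .
\]
The difference $v_{z'}-v_z$ vanishes for $y\ge y_0+1$. Otherwise it equals $\delta^2U_\delta'(1-w(y))+O(\delta^3)$, because there $\partial_xV^\pm=\zeta'(P)h'(1-w)$ and $|\partial_x^2V^\pm|\le C/\delta$. By \eqref{e.frsb}, \eqref{e.dv} and \eqref{e.w}, the last display equals
\[
\mcl E_1(W)\,\rho(U_\delta)\,\vartheta(U_\delta)\,(U_\delta')^2\,\delta^5+O(\delta^6).
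\]
Inserting this and \eqref{e.loss} into \eqref{e.upper1}, and passing to the limit in the Riemann sums, we arrive at
\begin{equation}\label{e.upper2}
\limsup_{L\to\infty}L^{5/2-d}\,\mcl I_L^+\le\int_0^1\Big(\mcl E_1(W)\,\beta^2\gamma\rho\,\vartheta\,(U')^2+\mcl E_2(W)\frac{\gamma^2(U')^4}{2\beta^2\mu\,\vartheta^3}\Big)\d x .
\end{equation}
Here $\rho$, $\mu$ and $\vartheta$ are evaluated at $|U(x)|$, and the integrand is zero where $U=0$.

\textit{Step~4.} We optimize over $\vartheta$, $U$ and $W$. First, \eqref{e.upper2} extends to every smooth positive $\vartheta$ on $[0,q]$. Indeed, we can apply it to $\vartheta(t)t/(t+\eta)$ and let $\eta\to0$, using that $(U')^4/|U|^3$ is bounded. Next, it extends to every increasing $C^1$ function $U:[0,1]\to(-q,q)$ with $U(0)\le p_1$ and $U(1)\ge p_2$. Indeed, such a function is a limit in $W^{1,4}$ of smooth nondecreasing functions that satisfy the strict inequalities, are constant near $0$ and $1$, and equal $(x-x_0)^{15}$ near their zero $x_0$, if they have one.

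The right-hand side of \eqref{e.upper2} increases if we replace $\rho$ by $\rho+\eta$. Let $\kappa_\eta$, $\lambda_\eta$ and $\theta_\eta$ be the corresponding versions of $\kappa$, $\lambda$ and $\theta_\star$. We choose $\vartheta=\theta_\eta$, and we let $U$ solve $\kappa_\eta(U)(U')^{5/2}=\lambda_\eta$ with $U(0)=p_1$, so that $U(1)=p_2$. By \eqref{e.thetastar}, the coefficients of $\mcl E_1(W)$ and $\mcl E_2(W)$ are then both equal to $\lambda_\eta$. Letting $\eta\to0$ and using Proposition~\ref{p.layer}(1), we conclude that
\[
\limsup_{L\to\infty}L^{5/2-d}\,\mcl I_L^+\le c_\star\lambda .
\]
Together with \eqref{e.lower}, this proves Theorem~\ref{t.main}. \qed

\end{document}
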